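\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Griffiths groups of hyperk\"ahler varieties]{Griffiths groups of very general hyperk\"ahler varieties of Kummer type}
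\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every even dimension $\geq 30$ there are locally complete families of polarized hyperk\"ahler varieties
whose very general member has a Griffiths group of infinite rank.
The varieties are of generalized Kummer type, and the cycles have trivial Abel-Jacobi invariant.
They come from $1$-cycles on the square of an abelian fourfold of Weil type,
and are detected by multivalued sections of an automorphic vector bundle for ${\rm SU}(2,2)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Up to a finite cover, a projective manifold with trivial canonical class is a product of manifolds of three kinds:
\begin{equation*}
\textrm{Calabi-Yau}, \qquad \textrm{abelian}, \qquad \textrm{hyperk\"ahler}.
\end{equation*}
The first two have been central to the study of the Griffiths group $\Griff^p(X)$,
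the group of nullhomologous cycles of codimension $p$ modulo algebraic equivalence.
(All cycles in this paper have rational coefficients.)
Griffiths \cite{Gr} found that it is nonzero for a very general quintic threefold.
It has infinite dimension for these threefolds by Clemens \cite{Cl},
and for all very general non-rigid Calabi-Yau threefolds by Voisin \cite{Vo1}.
For very general abelian varieties, infinite dimensionality was proved by Nori \cite{No1} in dimension $3$
and by Fakhruddin \cite{Fak} in dimension $5$.

This paper is concerned with the third kind.
Do homological and algebraic equivalence coincide on a very general polarized hyperk\"ahler variety?
They do on $K3$ surfaces.
To our knowledge, no locally complete family was known in which they differ.
We show that the answer is negative in all large dimensions.
Let $q$ denote the Beauville-Bogomolov form.

\begin{theorem}[\S \ref{ssec: Kummer}]\label{thm: HK}
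Let $(X,L)$ be a very general member of a locally complete family of polarized hyperk\"ahler varieties
of generalized Kummer type of dimension $2n$.
Assume that $n\geq 15$ and that $6(n+1)q(L)$ is a square.
Then $\Griff^p(X)$ is infinite-dimensional for $9\leq p\leq 2n-7$.
This already holds for the subspace spanned by cycles with trivial Abel-Jacobi invariant.
\end{theorem}

For each $n$, infinitely many degrees $q(L)$ satisfy the assumption.
By O'Grady \cite{OG}, the intermediate Jacobian $J^3(X)$ is an abelian fourfold of Weil type of discriminant $1$,
and the assumption says that its imaginary quadratic field is $\Q(\sqrt{-3})$.
Our cycles are first constructed on the square of this fourfold.

\begin{theorem}[\S \ref{ssec: general}]\label{thm: Weil}
Let $A$ be a very general abelian fourfold of Weil type for $\Q(\sqrt{-3})$ with discriminant $1$.
Then $\Griff^p(A\times A)$ is infinite-dimensional for $3\leq p\leq 7$.
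\end{theorem}

Both results are special cases of Theorem \ref{thm: general}.
It applies to any variety whose cohomology receives a certain $84$-dimensional Hodge structure $U\subset H^4(A\times A)$
by an algebraic correspondence.

Since $U$ has even weight, normal functions cannot see our cycles.
A family of $1$-cycles on $A\times A$ over a base $S$ has instead a class in $H^2(S,U)$.
We show that this class is determined by a section of an automorphic vector bundle of rank $14$ (\S \ref{sec: invariant}).
This has two consequences.
First, the class is invariant under algebraic equivalence,
because the bundle is trivial along a complete curve parametrizing cycles on a fixed variety.
Second, if one class is nonzero, its Hecke translates span an infinite-dimensional space.

The main work is to find one nonzero class.
We realize $A$ as the Prym variety of a cyclic triple cover of a \emph{bielliptic} curve of genus $2$.
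The bielliptic involution, which is not required to lift to the cover, defines a curve in $A\times A$ (\S \ref{sec: construction}).
When the genus $2$ curve breaks into two elliptic curves, the class of this curve gives the product of two Ceresa classes of genus $3$.
Such a product might still be supported on Noether-Lefschetz curves.
We exclude this by evaluating it at a pair of hyperelliptic curves through which no such curve passes (\S \ref{sec: nonvanishing}).

Our results leave the following cases open:
\begin{itemize}
\item Other polarizations, and smaller $n$. We do not claim that the bound $15$ is optimal.
\item Very general varieties of $K3^{[n]}$ type.
\item The fourfold $A$ itself, rather than its square.
\end{itemize}

Several ingredients come from earlier work.
The use of Hecke translates is due to Nori \cite{No1}, and Fakhruddin \cite{Fak} applied it to classes in $H^2$ of the base.
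Nori \cite{No2} computed Koszul cohomology over Siegel space by Kostant's theorem.
Keast and Kerr \cite{KK} extended this to other Hermitian domains,
and obtained infinite-dimensional Griffiths groups for a family of Weil \emph{sixfolds} by the Abel-Jacobi map.
We follow Ma \cite{Ma} in treating an infinitesimal invariant as a multivalued automorphic form.
Higher infinitesimal invariants were used to detect algebraic inequivalence by Ikeda \cite{Ik} and Voisin \cite{Vo2},
and Lemma \ref{lem: Ceresa} uses the adjoint forms of Collino and Pirola \cite{CP}.
Prym varieties of cyclic triple covers were studied in connection with Weil type by Schoen \cite{Sc} and Faber \cite{Fab}.
The passage from $A$ to $X$ rests on theorems of O'Grady \cite{OG}, Markman \cite{Mar}, Voisin \cite{Vo3} and Foster \cite{Fo}.
We do not need the recent preprints \cite{FF}, \cite{WW} on the Hodge conjecture for varieties of Kummer type.

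\section{Abelian fourfolds of Weil type}\label{sec: Weil}

In this section we fix notation for the moduli of Weil fourfolds, for which we refer to \cite{vG},
and attach a cohomology class to a family of $1$-cycles.

\subsection{Modular varieties}\label{ssec: modular}

Let $K=\Q(\sqrt{-3})$.
Let $A$ be a polarized abelian fourfold with an embedding $K\subset {\rm End}(A)_{\Q}$
such that the Rosati involution induces complex conjugation.
Then $H=H_1(A,\Q)$ is a Hermitian space of dimension $4$ over $K$.
We say that $A$ is of \emph{Weil type} if the signature is $(2,2)$.
Its \emph{discriminant} is the determinant of $H$ in $\Q^{\times}/N(K^{\times})$.
We always take discriminant $1$. This determines the Hermitian space $H$.

Let $G={\rm SU}(H)$, and let $\D$ be the $4$-dimensional Hermitian symmetric domain of $G(\R)={\rm SU}(2,2)$.
We choose a lattice in $H$ and a neat congruence subgroup $\Gamma\subset G(\Q)$ preserving it.
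Then $M=\Gamma\backslash\D$ is a smooth quasi-projective variety carrying an abelian scheme $\A\to M$.
Every $A$ as above is isogenous to a fiber.
For a morphism $S\to M$, we write $\A_S$ for the pullback and $\A_S^2=\A_S\times_S\A_S$.

The action of $K$ gives a decomposition $H_{\C}=W\oplus W^{\vee}$, with $G_{\C}={\rm SL}(W)$.
The following fact is well known.

\begin{lemma}\label{lem: HC}
If $A$ is very general, the Hodge conjecture holds for all powers $A^N$.
\end{lemma}

\begin{proof}
The Hodge group of $A$ is $G$ (see \cite{vG}).
By the invariant theory of ${\rm SL}(W)$, the ring of $G$-invariants in $H^{\ast}(A^N,\C)$ is generated by contractions and determinants.
The former are combinations of divisor classes.
The latter are combinations of pullbacks, by homomorphisms $A^N\to A$, of the Weil classes $\wedge^4W\oplus\wedge^4W^{\vee}$.
These are algebraic by Schoen \cite{Sc}.
\end{proof}

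\subsection{The variation $U$}\label{ssec: U}

We have
\begin{equation}\label{eqn: wedge2}
\wedge^2H_{\C}=\wedge^2W\oplus\wedge^2W^{\vee}\oplus\C\oplus\mathfrak{sl}(W).
\end{equation}
The last summand is defined over $\Q$.
We denote it by $\g$, and twist it so that it has weight $0$.
Let $U$ be the irreducible summand of $\Sym^2\g$ whose highest weight is twice the highest root.
It has multiplicity one, and so is defined over $\Q$.
Concretely, $U_{\C}$ is the traceless part of $\Sym^2W\otimes\Sym^2W^{\vee}$.
We write $\pr_U\colon \g\otimes\g\to\Sym^2\g\to U$ for the projection.

Both $\g$ and $U$ define polarizable variations of Hodge structure of weight $0$ on $M$.
We keep the same letters for their pullbacks.
Up to Tate twist, $U$ is a direct summand of $H_2(A)\otimes H_2(A)\subset H_4(A^2)$.
As $U$ is self-dual, it is also a direct summand of $H^4(A^2)$.

\subsection{The class of a $1$-cycle}\label{ssec: class}

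The cohomology of a smooth variety with coefficients in a polarizable variation of Hodge structure carries a mixed Hodge structure.
It is compatible with pullback, cup product and Gysin maps (\cite{De}, \cite{Sa}).
We write $\pi_{\ast}$ for integration along the fibers of a proper family.

Let $\mathcal{B}\to S$ be an abelian scheme, and $H_1$ its local system of first homology groups.
The zero section gives a splitting
\begin{equation*}
H^1(\mathcal{B},H_1)=H^1(S,H_1)\oplus H^0(S,{\rm End}\,H_1).
\end{equation*}
Let $\alpha=\alpha_{\mathcal{B}}\in F^0H^1(\mathcal{B},H_1)$ be the class $(0,{\rm id})$.
For a homomorphism $\psi\colon\mathcal{B}\to\mathcal{B}'$ we have
\begin{equation}\label{eqn: alpha}
\psi^{\ast}\alpha_{\mathcal{B}'}=H_1(\psi)(\alpha_{\mathcal{B}}).
\end{equation}

Let $h\in F^1H^2(\A,\g)$ be the $\g$-component of $\alpha\cup\alpha$.
Writing $h_1,h_2$ for its two pullbacks to $\A^2$, we put
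\begin{equation*}
\theta=\pr_U(h_1\cup h_2)\in F^2H^4(\A^2,U).
\end{equation*}
On each fiber, $\theta$ is a nonzero multiple of the projection $H_4(A^2)\to U$.
If $S$ is a smooth variety over $M$ and $Z\in\CH^7(\A_S^2)$ is a family of $1$-cycles, we define
\begin{equation*}
c(Z)=\pi_{\ast}([Z]\cup\theta)\in F^1H^2(S,U).
\end{equation*}

\section{Infinitesimal invariants}\label{sec: invariant}

In this section we convert $c(Z)$ into a section of an automorphic vector bundle (\S \ref{ssec: Koszul}).
The two consequences announced in \S \ref{sec: intro} are proved in \S \ref{ssec: alg} and \S \ref{ssec: Hecke}.

\subsection{The filtered de Rham complex}\label{ssec: DR}

Let $V$ be a polarizable variation of Hodge structure on a smooth quasi-projective variety $S$.
Its holomorphic de Rham complex $\DR(V)$ is filtered by the subcomplexes
$F^p\DR(V)=(F^{p-\bullet}V\otimes\Omega_S^{\bullet},\nabla)$.
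The graded pieces
\begin{equation*}
\K^p_S(V)=({\rm Gr}_F^{p-\bullet}V\otimes\Omega_S^{\bullet},\overline{\nabla})
\end{equation*}
are complexes of vector bundles, called the \emph{Koszul complexes}.
We write $H^k\K^p_S(V)$ for their cohomology sheaves.

The space $F^pH^k(S,V_{\C})$ is the hypercohomology of the logarithmic extension of $F^p\DR(V)$ to a normal crossing compactification.
Restricting to $S$, we obtain a map
\begin{equation}\label{eqn: rho}
F^pH^k(S,V_{\C})\longrightarrow\HH^k(S,F^p\DR(V)),
\end{equation}
compatible with the operations recalled in \S \ref{ssec: class}.
Its composite with the natural map to $H^k(S,V_{\C})$ is the inclusion, so \eqref{eqn: rho} is injective.

For $c\in F^pH^k(S,V_{\C})$ and $t\in S$, we denote by $\delta_tc$ the image of $c$ in the $k$-th cohomology of the fiber $\K_S^p(V)|_t$.
This is the first infinitesimal invariant of $c$ at $t$.
If the period map of $V$ has zero differential at $t$, then $\delta_tc$ is simply an element of ${\rm Gr}_F^{p-k}V_t\otimes\Omega^k_{S}|_t$.

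\subsection{The automorphic vector bundle}\label{ssec: Koszul}

The complexes $\K^p_M(U)$ descend from $G(\R)$-equivariant complexes on $\D$.
Therefore
\begin{equation*}
\E=H^2\K^2_M(U)
\end{equation*}
is an automorphic vector bundle. We use the same letter for the equivariant bundle on $\D$.

\begin{lemma}\label{lem: Kostant}
Let $\phi\colon S\to M$ be a smooth morphism, and let $k\leq 2$ and $p\geq 1$.
Then $H^k\K^p_S(U)=0$ unless $(k,p)=(2,2)$, and $H^2\K^2_S(U)=\phi^{\ast}\E$.
\end{lemma}

\begin{proof}
First let $S=M$.
The tangent space of $\D$ at a point is the abelian Lie algebra $\mathfrak{n}=\g^{-1,1}$.
The fiber of $\K^p_M(U)$ is the part of Hodge type $(p,-p)$ of the complex $U_{\C}\otimes\wedge^{\bullet}\mathfrak{n}^{\vee}$,
which computes $H^{\bullet}(\mathfrak{n},U_{\C})$ (see \cite{KK} \S 2.4).
We choose simple roots $\beta_1,\beta_2,\beta_3$ of $\mathfrak{sl}_4$ such that $\mathfrak{n}$ is the nilradical attached to $\beta_2$.
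A weight vector has type $(p,-p)$, where $-p$ is the coefficient of $\beta_2$ in its weight.
The highest weight of $U$ is $\lambda=2(\beta_1+\beta_2+\beta_3)$.

By Kostant's theorem (\cite{Ko} Theorem 5.14), $H^k(\mathfrak{n},U_{\C})$ is the sum of the irreducible representations of the Levi subalgebra
with highest weights $w(\lambda+\rho)-\rho$, where $w$ runs over the minimal coset representatives of length $k$.
For $k\leq2$ these are $1$, $s_2$, $s_2s_1$, $s_2s_3$, and the weights are
\begin{equation*}
\begin{array}{lll}
k=0: & \lambda & (p=-2),\\
k=1: & \lambda-\beta_2 & (p=-1),\\
k=2: & \lambda-3\beta_1-4\beta_2, \quad \lambda-4\beta_2-3\beta_3 \quad & (p=2).
\end{array}
\end{equation*}
This proves the lemma for $M$. The last two representations have dimension $7$, so $\E$ has rank $14$.

In general, $\K^p_S(U)$ contains $\phi^{\ast}\K^p_M(U)$, and the quotient is filtered with graded pieces
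\begin{equation*}
\phi^{\ast}\K_M^{p-j}(U)\otimes\Omega^j_{S/M}[-j],\qquad j\geq1.
\end{equation*}
By the first two lines of the table, such a piece can have cohomology in degree $k\leq2$ only if $p=k-2$.
This is impossible for $p\geq1$.
\end{proof}

\begin{proposition}\label{prop: f}
For every smooth morphism $\phi\colon S\to M$ there is an injective linear map
\begin{equation*}
F^1H^2(S,U_{\C})\hookrightarrow H^0(S,\phi^{\ast}\E),\qquad c\mapsto f_c,
\end{equation*}
to the space of holomorphic sections.
It commutes with pullback by any $M$-morphism between varieties smooth over $M$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: Kostant}, the groups $\HH^1(\K^1_S)$, $\HH^2(\K^1_S)$ and $\HH^2(F^3\DR)$ vanish,
and $\HH^2(\K^2_S)=H^0(S,\phi^{\ast}\E)$.
Hence we have natural maps
\begin{equation*}
\HH^2(S,F^1\DR(U))\stackrel{\simeq}{\longleftarrow}\HH^2(S,F^2\DR(U))\hookrightarrow H^0(S,\phi^{\ast}\E).
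\end{equation*}
It remains to compose with \eqref{eqn: rho}.
\end{proof}

\subsection{Algebraic equivalence}\label{ssec: alg}

Let $S$ be connected and smooth over $M$.
Let $\X\to S$ be a smooth projective family, and $Z$ a cycle on $\X$ of relative dimension $k$.
These data are defined over a countable algebraically closed field $k_0\subset\C$.
A point $s\in S(\C)$ is called \emph{generic} if it lies on no proper subvariety defined over $k_0$.

\begin{proposition}\label{prop: alg}
Assume that $Z_s$ is algebraically equivalent to zero for a generic point $s$.
Then for every $\vartheta\in F^{k+1}H^{2k+2}(\X,U_{\C})$, the class
$c=\pi_{\ast}([Z]\cup\vartheta)\in F^1H^2(S,U_{\C})$ vanishes.
\end{proposition}

\begin{proof}
We spread out the algebraic equivalence.
This gives a smooth dominant morphism $S'\to S$,
a smooth projective family of connected curves $\mathcal{T}\to S'$ with two sections $t_0,t_1$,
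and a cycle $\Xi$ on $\X\times_S\mathcal{T}$, such that
$Z|_{S'}=t_1^{\ast}\Xi-t_0^{\ast}\Xi$ in the Chow group.
Put
\begin{equation*}
c'=\pi_{\ast}([\Xi]\cup\vartheta)\in F^1H^2(\mathcal{T},U_{\C}).
\end{equation*}
Since $\mathcal{T}$ is smooth over $M$, the section $f_{c'}$ is defined.
It is a holomorphic section of a bundle pulled back from $S'$, so it is constant on the compact fibers of $\mathcal{T}\to S'$.
Therefore $f_c|_{S'}=t_1^{\ast}f_{c'}-t_0^{\ast}f_{c'}=0$.
This gives $f_c=0$, and so $c=0$ by Proposition \ref{prop: f}.
\end{proof}

\subsection{Hecke translates}\label{ssec: Hecke}

The following is a version of the argument of Nori \cite{No1}.

\begin{proposition}\label{prop: Hecke}
Assume that $c(Z)\neq0$ for some \'etale morphism $S\to M$ and some $Z\in\CH^7(\A_S^2)$.
Then for every $r$ there exist a connected variety $S_r$ \'etale over $M$ and cycles $Z_1,\dots,Z_r\in\CH^7(\A^2_{S_r})$
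such that $c(Z_1),\dots,c(Z_r)$ are linearly independent.
\end{proposition}

\begin{proof}
We may assume that $S$ is connected.
The section $f=f_{c(Z)}$ is nonzero, and stays so when we shrink $S$.
Thus we may also assume that $S$ is finite over a Zariski open set of $M$.
Let $\D^{\circ}\subset\D$ be the inverse image of that open set.
We regard $f$ as a finitely-valued section of $\E$ on $\D^{\circ}$, whose branches are permuted by $\Gamma$.

Let $\gamma\in G(\Q)$ and $M_{\gamma}=(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\D$.
The maps $x\mapsto x$ and $x\mapsto\gamma x$ define finite \'etale morphisms $p_1,p_2\colon M_{\gamma}\to M$.
A multiple $N\gamma$ defines an isogeny $p_1^{\ast}\A\to p_2^{\ast}\A$.
We pull $Z$ back by $p_1$ and push it forward by the square of this isogeny.
This is a cycle over a base which is \'etale over $M$ via $p_2$.
By \eqref{eqn: alpha}, its class is $N^4\gamma(c(Z))$.
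Hence every branch of the translate $\gamma f$ is, up to a constant, a branch of the section attached to a cycle.

For a finite set $\Sigma\subset G(\Q)$, let $\D_{\Sigma}=\bigcap_{\gamma\in\Sigma}\gamma\D^{\circ}$.
This is the complement of a proper analytic subset, so it is connected.
The branches of $\gamma f$, $\gamma\in\Sigma$, span a complex local system $\mathcal{V}_{\Sigma}$
inside the sheaf of sections of $\E$ on $\D_{\Sigma}$.
It suffices to show that the rank of $\mathcal{V}_{\Sigma}$ is unbounded.
Indeed, given $r$ independent branches at a point, we take for $S_r$ the corresponding component of the fiber product of their bases over $M$.

Suppose that the rank attains a maximum at $\Sigma$. We may assume $1\in\Sigma$.
For any $\gamma,\gamma'$, the local systems $\gamma\mathcal{V}_{\Sigma}=\mathcal{V}_{\gamma\Sigma}$ and $\gamma'\mathcal{V}_{\Sigma}$
are both equal to $\mathcal{V}_{\gamma\Sigma\cup\gamma'\Sigma}$ where they are both defined.
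Since $G(\Q)$ is dense in $G(\R)$, the open sets $\gamma\D_{\Sigma}$ cover $\D$.
So these local systems glue to a local system on $\D$, which is constant.
Its global sections form a finite-dimensional subspace of $H^0(\D,\E)$.
This subspace is stable under $G(\Q)$, and hence under $G(\R)$.

The branches of $f$ now extend to finitely many vectors in this representation, and they are permuted by $\Gamma$.
By the Borel density theorem, they are fixed by $G(\R)$.
However, the fiber of $\E$ at $x\in\D$ has Hodge type $(2,-2)$.
The circle in $G(\R)$ defining the Hodge structure at $x$ therefore acts on it by a nontrivial character.
So $\E$ has no nonzero invariant section, and $f=0$. This is a contradiction.
\end{proof}

\section{The main construction}\label{sec: construction}

In this section we construct a cycle to which Proposition \ref{prop: Hecke} applies.
The moduli space is introduced in \S \ref{ssec: covers} and compared with $M$ in \S \ref{ssec: dominance}.
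The cycle is defined in \S \ref{ssec: cycle}.

\subsection{Triple covers of bielliptic curves}\label{ssec: covers}

Let $Y$ be a smooth curve of genus $g\geq1$ with two distinct points $a,b$, and let $L$ be a line bundle with $L^3\simeq\OO_Y(a+2b)$.
These data define a $\mu_3$-cover $C\to Y$, branched at $a$ and $b$ with mutually inverse local monodromies.
Putting $L'=L^{-1}(a+b)$, we have the eigenspace decomposition
\begin{equation*}
H^0(K_C)=H^0(K_Y)\oplus H^0(K_Y\otimes L)\oplus H^0(K_Y\otimes L').
\end{equation*}
All three summands have dimension $g$.
The \emph{Prym variety} is the quotient of $J(C)$ by the image of $J(Y)$.
It has an action of $K$ with signature $(g,g)$.

Now let $g=2$.
By a \emph{bielliptic pair} $(Y,\sigma)$ we mean either a smooth curve of genus $2$ with an involution whose quotient has genus $1$,
or a union of two elliptic curves at one point with an involution exchanging them.
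Pairs of the second kind are limits of pairs of the first kind, as the two branch points of $Y\to Y/\sigma$ come together.

Let $\Hur$ be the moduli stack of tuples $(Y,\sigma,a,b,C\to Y)$.
Here $(Y,\sigma)$ is a bielliptic pair, $a\neq b$ are smooth points of $Y$,
and $C\to Y$ is an admissible $\mu_3$-cover with the above local monodromies at $a,b$ such that $C$ is of compact type.
No compatibility between $\sigma$ and the cover is imposed.
The stack of admissible covers is flat and quasi-finite over $\overline{\mathcal{M}}_{2,2}$ (\cite{ACV} \S 3).
Hence $\Hur$ has pure dimension $4$, and the locus $\Hur^{\circ}$ where $Y$ is smooth is dense.

\subsection{The Prym map}\label{ssec: dominance}

\begin{proposition}\label{prop: dominance}
The period map of the Prym varieties is a local isomorphism to the symmetric domain of ${\rm SU}(2,2)$
at a general point of every component of $\Hur^{\circ}$.
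\end{proposition}

\begin{proof}
Let $Q$ span the line of $\sigma$-anti-invariant elements of $H^0(K_Y^2)$.
The cotangent space of $\Hur^{\circ}$ is $H^0(K_Y^2(a+b))/\C Q$, and the codifferential of the period map is induced by multiplication.
So we have to show that
\begin{equation}\label{eqn: mult}
\bigl(H^0(K_Y\otimes L)\otimes H^0(K_Y\otimes L')\bigr)\oplus\C Q\longrightarrow H^0(K_Y^2(a+b))
\end{equation}
is injective at a general point.

We fix $(Y,\sigma)$, and consider the surface of all triples $(a,b,L)$ with $L^3\simeq\OO_Y(a+2b)$, allowing $a=b$.
It is the pullback of the \'etale cover ${\rm Pic}^1(Y)\to{\rm Pic}^3(Y)$ by the map $(a,b)\mapsto a+2b$.
This map is surjective on fundamental groups, so the surface is irreducible.
Both sides of \eqref{eqn: mult} have dimension $5$ at all of its points.
It is therefore enough to find one triple for which \eqref{eqn: mult} is injective.

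Choose a point $x\in Y$ which is neither a Weierstrass point nor a zero of $Q$.
The pencil $|3x|$ is base point free.
Its ramification divisor has degree $8$ and multiplicity $2$ at $x$.
So it has a member $a+2b$ with $a,b\neq x$. We take $L=\OO_Y(x)$.
If $L'=\OO_Y(a+b-x)$ were effective, we would have $a+b\sim K_Y$, and $|3x|=|K_Y+b|$ would have a base point.
Thus $H^0(L')=0$.

We have $H^0(K_Y\otimes L)=H^0(K_Y)$.
By the base point free pencil trick, the kernel of the multiplication on the first summand of \eqref{eqn: mult} is $H^0(L')=0$.
Its image consists of sections vanishing at $x$, while $Q(x)\neq0$.
\end{proof}

\subsection{The cycle}\label{ssec: cycle}

Let $S$ be a smooth connected variety mapping to $\Hur$, with family of covers $\mathcal{C}\to\mathcal{Y}\to S$.
Assume that the Prym varieties have discriminant $1$.
We take their homology as the lattice in \S \ref{ssec: modular}.
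After a finite \'etale base change, the Prym scheme is then $\A_S$ for a morphism $S\to M$.

We take the Abel-Jacobi map $\mathcal{C}\to J(\mathcal{C})$ based at the point over $a$.
It is also defined on the singular fibers, since they are of compact type.
On each component of such a fiber it is a translate of the Abel-Jacobi map of that component (see \cite{CE}).
Composing with the projection and with the norm map, we obtain
\begin{equation*}
u\colon\mathcal{C}\to\A_S,\qquad v\colon\mathcal{C}\to J(\mathcal{Y}).
\end{equation*}
Let $\mathcal{P}$ be the rigidified Poincar\'e bundle on $J(\mathcal{Y})\times_SJ(\mathcal{Y})$. We define
\begin{equation*}
Z_{\sigma}=(u\times u)_{\ast}(v\times\sigma v)^{\ast}c_1(\mathcal{P})\;\in\CH^7(\A_S^2).
\end{equation*}
Up to sign and fibers of the two projections, this is the image of the curve in $C\times C$ lying over the graph of $\sigma$.

The class $c(Z_{\sigma})$ can be expressed through
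\begin{equation}\label{eqn: nu}
\nu=\pi_{\ast}(u^{\ast}h\cup v^{\ast}\alpha)\;\in F^0H^1(S,\g\otimes H_1(Y)),
\end{equation}
which is a component of the Ceresa class of $C$.
Let $\langle\cdot,\cdot\rangle$ denote cup product combined with the intersection form on $H_1(Y)$.
We have $c_1(\mathcal{P})=\pm\langle\pr_1^{\ast}\alpha,\pr_2^{\ast}\alpha\rangle$.
Indeed, both sides are homogeneous of bidegree $(1,1)$ for multiplication by integers, and they agree on fibers.
The projection formula now gives
\begin{equation}\label{eqn: square}
c(Z_{\sigma})=\pm\pr_U\langle\nu,\sigma\nu\rangle.
\end{equation}

\begin{theorem}\label{thm: nonzero}
There is a smooth variety $S$ mapping to $\Hur$, with Prym varieties of discriminant $1$,
such that $S\to M$ is \'etale and $c(Z_{\sigma})\neq0$.
\end{theorem}

\section{Proof of Theorem \ref{thm: nonzero}}\label{sec: nonvanishing}

We specialize \eqref{eqn: square} to a surface in the boundary of $\Hur$.
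The tools for this are prepared in \S \ref{ssec: generic}.
We study the two components of the degenerate curve in \S \ref{ssec: genus 3}, and glue them in \S \ref{ssec: glue}.

\subsection{Generic vanishing}\label{ssec: generic}

A cohomology class on an irreducible variety is called \emph{generically zero} if it vanishes on a nonempty Zariski open set.
By the trace map, this can be tested after a dominant generically finite base change.

\begin{lemma}\label{lem: specialization}
Let $T\to S$ be a morphism of smooth connected varieties, and $V$ a local system on $S$.
If $c\in H^k(S,V)$ is generically zero, so is its pullback to $T$.
\end{lemma}

\begin{proof}
First let $i\colon T\hookrightarrow S$ be a divisor.
Shrinking $S$ around the generic point of $T$, we may assume that $T$ is principal and that $c$ vanishes on $S-T$.
Then $c=i_{\ast}c'$ by the Gysin sequence, and $i^{\ast}c=c_1(N_{T/S})\cup c'=0$.
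In general, we embed $T$ in $T\times S$ as the graph.
Near the generic point of $T$, this embedding is a composite of embeddings of smooth divisors.
\end{proof}

\begin{lemma}\label{lem: NL}
Let $V$ be a polarizable variation of Hodge structure of weight $0$ on a smooth surface $T$.
Let $\kappa\in F^1H^2(T,V)$ be a rational class which is generically zero.
If $V_t$ contains no nonzero Hodge class, then $\delta_t\kappa=0$.
\end{lemma}

\begin{proof}
The class $\kappa$ vanishes outside a curve. Let $D_j$ be the normalizations of its components.
Then $\kappa$ lies in the image of the Gysin map
\begin{equation*}
\textstyle\bigoplus_jH^0(D_j,V)(-1)\longrightarrow H^2(T,V).
\end{equation*}
The source is a polarizable pure Hodge structure.
By strictness and semisimplicity, $\kappa$ is the image of a Hodge class $(\kappa_j)_j$.
Each $\kappa_j$ is a flat section which is a Hodge class at every point of $D_j$.
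So $\kappa_j=0$ whenever $D_j$ passes through $t$.
Hence $\kappa$ vanishes on a Zariski neighborhood of $t$.
\end{proof}

\subsection{Triple covers of an elliptic curve}\label{ssec: genus 3}

Let $E$ be an elliptic curve.
For $t\in E-E[3]$, let $C_t\to E$ be the cover of genus $3$ defined by
\begin{equation*}
a=3t,\qquad b=0,\qquad L=\OO_E(t),
\end{equation*}
where $3t$ is taken in the group law.
These covers form a family over a Zariski open set $B\subset E-E[3]$ which contains the points of order $2$.
The homology of the Prym surface is $W_t\oplus W_t^{\vee}$ with $\dim W_t=2$.
As in \S \ref{ssec: U}, the spaces $\mathfrak{sl}(W_t)$ form a rational variation $\s$ of weight $0$ and rank $3$ on $B$.
The formula \eqref{eqn: nu} defines a class
\begin{equation*}
\nu_B\in F^0H^1(B,\s\otimes H_1(E)).
\end{equation*}
Let $e$ be a generator of the $(-1,0)$-part of $H_1(E,\C)$.

Suppose that $t$ has order $2$.
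We write $E$ as $y^2=x(x-1)(x-\lambda)$ with $t=(0,0)$.
Then $a=t$, and $C_t$ is obtained by adjoining $z=x^{1/3}$.
Putting $w=y/z$, we find that $C_t$ is the hyperelliptic curve
\begin{equation}\label{eqn: hyperelliptic}
C(\lambda)\; : \; w^2=z(z^3-1)(z^3-\lambda).
\end{equation}

\begin{lemma}\label{lem: Ceresa}
Let $t\in B$ have order $2$.
Then the period map of the curves $C_t$ has zero differential at $t$, and
\begin{equation*}
\delta_t\nu_B=(m\otimes\bar{e}+m'\otimes e)\otimes dt
\end{equation*}
where $m\in\s_t^{-1,1}$ and $m'\in\s_t^{0,0}$ are both nonzero.
\end{lemma}

\begin{proof}
Write $C=C_t$, and let $\omega_j=z^jdz/w$ for $j=0,1,2$.
The automorphism $(z,w)\mapsto(\zeta z,\zeta^2w)$, $\zeta\in\mu_3$, multiplies $\omega_j$ by $\zeta^{j-1}$.
The form $\omega_1$ comes from $E$, and
\begin{equation}\label{eqn: conic}
\omega_0\omega_2=\omega_1^2.
\end{equation}
Let $\xi\in H^1(T_C)^{\mu_3}=H^1(T_E(-a-b))$ be the Kodaira-Spencer class.
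It is nonzero, because $a-b=3t$ moves to first order.
It annihilates $\omega_1^2$, because $E$ is constant.
By \eqref{eqn: conic} it annihilates $\omega_0\omega_2$, and by invariance it annihilates the other products $\omega_i\omega_j$.
This proves the first assertion.

The Jacobian is thus constant to first order.
Pulling back its invariant $1$-forms by the Abel-Jacobi map, we obtain $\mu_3$-equivariant lifts $\tilde{\omega}_j$ of $\omega_j$ in the extension
\begin{equation}\label{eqn: extension}
0\to\OO_C\,dt\to\Omega^1_{\mathcal{C}}|_C\to K_C\to0,
\end{equation}
whose class is $\xi$.
We define $\eta_{ij}\in H^0(K_C)$ by $\tilde{\omega}_i\wedge\tilde{\omega}_j=dt\wedge\eta_{ij}$.
Griffiths' formula for the infinitesimal Abel-Jacobi map (see \cite{CP}) says that, up to a nonzero constant,
the infinitesimal invariant of the Ceresa class is the functional
\begin{equation}\label{eqn: Griffiths}
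\omega_i\wedge\omega_j\wedge\bar{\omega}_k\;\mapsto\;\int_C\eta_{ij}\wedge\bar{\omega}_k.
\end{equation}
By equivariance, there are constants $c_0,c_1,c_2$ with
\begin{equation*}
\eta_{10}=c_0\omega_0,\qquad\eta_{20}=c_1\omega_1,\qquad\eta_{12}=c_2\omega_2.
\end{equation*}
Put $n_j=\int_C\omega_j\wedge\bar{\omega}_j\neq0$.
The components $m$ and $m'$ are detected by evaluating \eqref{eqn: Griffiths} on
\begin{equation*}
n_1^{-1}\omega_2\wedge\omega_0\wedge\bar{\omega}_1
\qquad\textrm{and}\qquad
\omega_1\wedge(n_0^{-1}\omega_0\wedge\bar{\omega}_0-n_2^{-1}\omega_2\wedge\bar{\omega}_2).
\end{equation*}
The values are $c_1$ and $c_0-c_2$.

Since the $\tilde{\omega}_j$ are three sections of a bundle of rank $2$, we have
$\eta_{01}\omega_2+\eta_{12}\omega_0+\eta_{20}\omega_1=0$.
By \eqref{eqn: conic}, this means $c_1=c_0-c_2$.
Suppose that $c_1=0$.
Then $\tilde{\omega}_0$ and $\tilde{\omega}_2$ generate a subsheaf of rank $1$.
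As $\omega_0$ and $\omega_2$ have no common zero, this subsheaf maps isomorphically to $K_C$.
So \eqref{eqn: extension} splits, which contradicts $\xi\neq0$.
\end{proof}

\begin{lemma}\label{lem: no Hodge}
Let $E$ be very general, and let $t_1\neq t_2$ be points of order $2$.
Then $\s_{t_1}\otimes\s_{t_2}$ contains no nonzero Hodge class.
\end{lemma}

\begin{proof}
We may take $t_1=(0,0)$ and $t_2=(1,0)$.
Then $C_{t_1}=C(\lambda)$, and the substitution $x\mapsto1-x$ shows that $C_{t_2}\simeq C(1-\lambda)$.
Let $\s(\lambda)$ be the variation on $\C-\{0,1\}$ attached to the family \eqref{eqn: hyperelliptic}.

At $\lambda=1$, the curve $C(\lambda)$ degenerates to a rational curve with three nodes.
So the Prym surface has totally toric reduction, and a power of the local monodromy on $W$ is a nontrivial unipotent element.
By Deligne's semisimplicity theorem \cite{De}, the connected algebraic monodromy group contains ${\rm SL}(W)$.
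Hence $\s(\lambda)$ is irreducible under every subgroup of finite index of the fundamental group,
and its local monodromy at $1$ has infinite order.

At $\lambda=0$, four of the eight branch points of \eqref{eqn: hyperelliptic} come together.
The stable limit consists of two elliptic curves meeting in two points, and has toric rank $1$.
This toric rank is accounted for by $E$.
So the Prym surface has potentially good reduction, and the local monodromy of $\s(\lambda)$ at $0$ has finite order.

For very general $\lambda$, a Hodge class in $\s(\lambda)\otimes\s(1-\lambda)$ is invariant under a subgroup of finite index.
If it were nonzero, it would give an isomorphism $\s(\lambda)^{\vee}\simeq\s(1-\lambda)$ of local systems on a finite cover.
This is impossible, in view of their local monodromies at $\lambda=1$.
\end{proof}

\subsection{Degeneration to compact type}\label{ssec: glue}

We fix a very general $E$ and put $T=B\times B$.
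For $(t_1,t_2)\in T$, we glue the point of $C_{t_1}$ over $b$ to the point of $C_{t_2}$ over $a$.
The local monodromies at these points are inverse to each other.
So we obtain an admissible $\mu_3$-cover $C\to Y=E\cup E$, and $C$ is of compact type.
Let $\sigma$ exchange the two copies of $E$ by the translation which matches the two branches of the node.
This defines a morphism $T\to\Hur$.
Along $T$ we have $W=W_1\oplus W_2$, where $W_i=W_{t_i}$.
The two Hermitian summands are isometric, since $B$ is connected.
Hence the discriminant is a square, and so is equal to $1$.

We take an irreducible component of an \'etale chart of $\Hur$ containing the generic point of the image of $T$,
add a level structure, and resolve singularities.
This gives a smooth connected fourfold $\bar{S}$ mapping to $\Hur$ and to $M$,
and a dominant generically finite morphism $T'\to T$ from a smooth surface such that $T'\to\Hur$ lifts to $\bar{S}$.
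By Proposition \ref{prop: dominance}, $\bar{S}\to M$ is \'etale on a nonempty Zariski open set $S$.
We show that $c(Z_{\sigma})\neq0$ on $S$.

We first compute $\nu$ along $T$.
Let $\s_i$ and $\nu_i$ be the pullbacks of $\s$ and $\nu_B$ by the $i$-th projection.
The block diagonal part of $\g_{\C}$ is $\mathfrak{k}=\s_{1,\C}\oplus\s_{2,\C}\oplus\C$.
On the $i$-th component of $\mathcal{C}$ we have
\begin{equation*}
u^{\ast}\alpha=\alpha_i+\tau_i,\qquad v^{\ast}\alpha=\epsilon_i+\tau_i'.
\end{equation*}
Here $\alpha_i,\epsilon_i$ are the corresponding classes for the family $C_{t_i}$,
and the translation terms $\tau_i,\tau_i'$ are pulled back from $T$.
The class $\pi_{\ast}(\alpha_i\cup\epsilon_i)$ is zero, because the Prym part of $H^1(C_{t_i})$ is orthogonal to $H^1(E)$.
The class $\pi_{\ast}(\alpha_i\cup\alpha_i)$ is a multiple of the identity of $W_i$.
Expanding \eqref{eqn: nu}, we obtain
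\begin{equation*}
\nu|_T=\nu_1+\nu_2+\nu_0,
\end{equation*}
where $\nu_0$ takes values in the tensor product of $\C\subset\mathfrak{k}$ with $H_1(Y)$.
Thus $\langle\nu,\sigma\nu\rangle$ takes values in $\Sym^2\mathfrak{k}$ along $T$.
Since $\sigma$ identifies the two copies of $H_1(E)$, its component in $\s_1\otimes\s_2\subset\Sym^2\mathfrak{k}$ is $2\kappa$, where
\begin{equation*}
\kappa=\langle\nu_1,\nu_2\rangle\;\in F^1H^2(T,\s_1\otimes\s_2)
\end{equation*}
and the pairing is now that of $H_1(E)$.

Next we check that $\pr_U$ does not lose this component.
The irreducible representation $\s_1\otimes\s_2$ of ${\rm GL}(W_1)\times{\rm GL}(W_2)$ occurs in $\Sym^2\mathfrak{k}$ with multiplicity one.
Take nonzero $w_i\in W_i$ and $\ell_i\in W_i^{\vee}$ with $\ell_i(w_i)=0$.
The element $(w_1\otimes\ell_1)\cdot(w_2\otimes\ell_2)$ of this summand is sent to
$w_1w_2\otimes\ell_1\ell_2\in\Sym^2W\otimes\Sym^2W^{\vee}$, which is nonzero and traceless.
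Hence the projection $\Sym^2\mathfrak{k}\to(\s_1\otimes\s_2)_{\C}$ factors through $\pr_U$ as a map of local systems.

Now suppose that $c(Z_{\sigma})$ vanishes on $S$.
By Lemma \ref{lem: specialization}, its pullback to $T'$ is generically zero.
By \eqref{eqn: square} and the last paragraph, $\kappa$ is generically zero on $T'$, and hence on $T$.
Let $t=(t_1,t_2)$ be a pair of distinct points of order $2$.
Lemmas \ref{lem: NL} and \ref{lem: no Hodge} give $\delta_t\kappa=0$.
On the other hand, Lemma \ref{lem: Ceresa} gives
\begin{equation*}
\delta_t\kappa=\pm\langle e,\bar{e}\rangle\,(m_1'\otimes m_2-m_1\otimes m_2')\otimes dt_1\wedge dt_2.
\end{equation*}
The two terms are nonzero, and lie in the different summands $\s_1^{0,0}\otimes\s_2^{-1,1}$ and $\s_1^{-1,1}\otimes\s_2^{0,0}$.
So $\delta_t\kappa\neq0$.
This contradiction proves Theorem \ref{thm: nonzero}. \qed

\section{Proof of the main theorems}\label{sec: proof}

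\subsection{The general statement}\label{ssec: general}

For a Weil fourfold $A$ as in \S \ref{sec: Weil}, we write $U_A$ for the corresponding fiber of $U$.

\begin{theorem}\label{thm: general}
Let $A$ be a very general abelian fourfold of Weil type for $\Q(\sqrt{-3})$ with discriminant $1$,
and let $X$ be a smooth projective variety.
Assume that $H^{2p-2}(X,\Q)$ has a sub Hodge structure isomorphic to $U_A(1-p)$
which lies in the image of an algebraic correspondence from a power of $A$.
Then the cycles with trivial Abel-Jacobi invariant span an infinite-dimensional subspace of $\Griff^p(X)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm: nonzero} and Proposition \ref{prop: Hecke},
for every $r$ we have cycles $Z_1,\dots,Z_r$ over $S_r$ with independent classes.
We fix a countable algebraically closed field $k_0$ over which $\A\to M$ and all these data are defined.
Up to isogeny, $A$ is the fiber over a generic point of $M$, and Lemma \ref{lem: HC} holds for it.

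Let $k=\dim X-p$.
By semisimplicity, the inclusion $U_A(1-p)\subset H^{2p-2}(X)$ lifts to a morphism of Hodge structures into the cohomology of a power of $A$.
By Lemma \ref{lem: HC}, we then have an algebraic correspondence $\Psi$ from $A^2$ to $X$ which induces
\begin{equation*}
H_4(A^2)\twoheadrightarrow U_A\hookrightarrow H_{2k+2}(X),
\end{equation*}
up to Tate twists. It sends $1$-cycles to $k$-cycles.

Fix $r$.
Spreading out $X$ and $\Psi$ over $k_0$, we obtain a connected variety $S$ smooth over $S_r$,
a smooth projective family $\X\to S$, and a relative correspondence $\Psi$ from $\A_S^2$ to $\X$.
The original data form the fiber over a generic point $s\in S$.
The image of the morphism of variations $\Psi^{\ast}\colon H^{2k+2}(X)\to H^4(A^2)$ is $U^{\vee}$.
By semisimplicity, there is a flat section $\vartheta_0$ of $H^{2k+2}(X)\otimes U$ of type $(k+1,k+1)$
such that $\Psi^{\ast}\vartheta_0$ is the restriction of $\theta$ to the fibers.
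The Leray spectral sequence of $\X\to S$ degenerates, and morphisms of mixed Hodge structures are strict.
So $\vartheta_0$ lifts to a class $\vartheta\in F^{k+1}H^{2k+2}(\X,U_{\C})$.

The class $\Psi^{\ast}\vartheta-\theta\in H^4(\A_S^2,U_{\C})$ vanishes on the fibers.
Multiplication by $2$ acts on the Leray piece $H^{4-j}(S,H^j(A^2)\otimes U)$ by $2^j$, and $[2]^{\ast}\theta=16\theta$.
Therefore
\begin{equation*}
P([2]^{\ast})\Psi^{\ast}\vartheta=\theta,\qquad\textrm{where}\quad P(x)=\prod_{j=0}^{3}\frac{x-2^j}{16-2^j}.
\end{equation*}
We put $Z_i'=\Psi_{\ast}P([2]_{\ast})Z_i$. By the projection formula,
\begin{equation*}
\pi_{\ast}([Z_i']\cup\vartheta)=c(Z_i)|_S.
\end{equation*}
These classes are linearly independent by Proposition \ref{prop: f}, because $S\to S_r$ is dominant.
By Proposition \ref{prop: alg}, the cycles $Z_{1,s}',\dots,Z_{r,s}'$ on $X$ are linearly independent modulo algebraic equivalence.

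Finally, $[2]_{\ast}$ acts on $H_2(A^2)$ by $4$, and on the intermediate Jacobian for $1$-cycles by $8$.
Since $P$ is divisible by $(x-4)(x-8)$, these cycles are nullhomologous and have trivial Abel-Jacobi invariant.
As $r$ is arbitrary, the theorem follows.
\end{proof}

By the hard Lefschetz theorem, $U_A$ occurs in $H^{2p-2}(A^2)$ for $3\leq p\leq7$.
Thus Theorem \ref{thm: Weil} is the case $X=A^2$.

\subsection{Varieties of Kummer type}\label{ssec: Kummer}

Let $(X,L)$ be a polarized hyperk\"ahler variety of generalized Kummer type of dimension $2n\geq4$.
It has $b_2=7$ and $b_3=8$. We put $A=J^3(X)$, and use the following results.
\begin{enumerate}
\item The fourfold $A$ is of Weil type for $\Q(\sqrt{-2(n+1)q(L)})$, with discriminant $1$.
As $(X,L)$ varies in a locally complete family, $A$ sweeps out a complete family of such fourfolds up to isogeny (O'Grady \cite{OG} \S 1.2).
\item The isomorphism $H_1(A,\Q)\simeq H^3(X,\Q)$ is induced by an algebraic correspondence
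(Markman \cite{Mar}; see \cite{Vo3} for this formulation).
\item There is an algebraic correspondence inducing a surjection $H_2(A,\Q)\to H^{4n-2}(X,\Q)$ (Voisin \cite{Vo3}).
\item The inverse of the Lefschetz isomorphism $H^2(X,\Q)\to H^{4n-2}(X,\Q)$ is algebraic (Foster \cite{Fo}).
\end{enumerate}

\begin{lemma}\label{lem: free}
If $n\geq15$, the cup product $\Sym^2H^2(X)\otimes\wedge^4H^3(X)\to H^{16}(X)$ is injective.
\end{lemma}

\begin{proof}
The statement is topological.
So we may assume that $X$ is the generalized Kummer variety in $J^{[n+1]}$ for an abelian surface $J$.
By Li, Qin and Wang \cite{LQW}, the ring $H^{\ast}(J^{[n+1]},\Q)$ is generated by classes of degree $2i+j$,
one for each $0\leq i\leq n$ and each member of a basis of $H^j(J)$.
By G\"ottsche \cite{Go}, its Poincar\'e polynomial is the coefficient of $y^{n+1}$ in
\begin{equation*}
\prod_{i\geq0}\prod_{j=0}^{4}\bigl(1-(-1)^jx^{2i+j}y^{i+1}\bigr)^{(-1)^{j+1}b_j(J)}.
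\end{equation*}
We have $2i+j\geq i+1$ unless $i=j=0$.
So in degrees $\leq n+1$, the Betti numbers are those of the free graded-commutative algebra on the generators of positive degree.
Hence there are no relations in these degrees.

The \'etale Galois cover $J\times X\to J^{[n+1]}$ gives $H^{\ast}(J^{[n+1]})=H^{\ast}(J)\otimes R$,
where $R\subset H^{\ast}(X)$ is the subring of $J[n+1]$-invariants.
Thus $R$ is the quotient by the four generators of degree $1$, and it is free in degrees $\leq n+1$ on the other generators.
There are $7$ of them in degree $2$ and $8$ in degree $3$, so they form bases of $H^2(X)$ and $H^3(X)$.
Since $16\leq n+1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: HK}]
By (1) and the assumption on $q(L)$, the fourfold $A$ is as in Theorem \ref{thm: general}.
By (2)--(4), both $H^2(X)$ and $H^3(X)$ are images of algebraic correspondences from $A$.
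So the image of the map in Lemma \ref{lem: free} lies in the image of an algebraic correspondence from $A^6$.

We show that it contains $U_A$.
Since the Hodge group of $A$ is $G$, it suffices to check this for representations of $G_{\C}={\rm Spin}(6)$.
Let $V=\wedge^2W\simeq\wedge^2W^{\vee}$ be the standard representation.
By (3), (4) and \eqref{eqn: wedge2}, we have $H^2(X,\C)\simeq V\oplus\C$.
By (2), we have
\begin{equation*}
\wedge^4H^3(X,\C)\supset\wedge^2W\otimes\wedge^2W^{\vee}\supset\Sym^2V.
\end{equation*}
Now $\Sym^2V\otimes\Sym^2V$ contains the representation of ${\rm SO}(6)$ with highest weight $(2,2,0)$.
This weight is twice the highest root, so the representation is $U_{\C}$.

Thus the hypothesis of Theorem \ref{thm: general} holds for $p=9$.
Multiplication by $c_1(L)^j$ is injective on $H^{16}(X)$ for $0\leq j\leq2n-16$.
So it also holds for $9\leq p\leq2n-7$.
\end{proof}

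\begin{remark}
The bound on $n$ was used only in Lemma \ref{lem: free}.
For every $n\geq2$, the tensor power $H^3(X)^{\otimes4}$ contains $U_A$ up to twist.
Hence, under the same assumption on $q(L)$, the group $\Griff^7(X^4)$ is infinite-dimensional for very general $(X,L)$.
\end{remark}

\end{document}
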